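\documentclass{amsart}

\usepackage{amssymb}
\usepackage{mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\bk}{\Bbbk}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\scO}{\mathscr{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\tcN}{{\widetilde{\mathcal{N}}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\PEx}{\mathfrak{E}}
\newcommand{\tilt}{\mathsf{T}}
\newcommand{\irr}{\mathsf{L}}
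\newcommand{\coweyl}{\mathsf{N}}
\newcommand{\Wf}{W_{\mathrm{f}}}
\newcommand{\fW}{{}^{\mathrm{f}}\hspace{-1pt}W}
\newcommand{\uH}{\underline{H}}
\newcommand{\uN}{\underline{N}}
\newcommand{\puN}{{}^p\hspace{-1pt}\underline{N}}
\newcommand{\Db}{D^{\mathrm{b}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\supp}{Supp}
\DeclareMathOperator{\wfd}{wfd}
\DeclareMathOperator{\ch}{ch}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\title[A proof of the Humphreys conjecture]{A proof of the Humphreys conjecture on support varieties of tilting modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

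\begin{abstract}
Let $G$ be a simply-connected semisimple group in characteristic $p$, with Coxeter number $h$. Humphreys conjectured that, for $p \geq h$, the support variety of an indecomposable tilting module is the closure of the nilpotent orbit attached to its highest weight by Lusztig's bijection. This was known for $\mathrm{SL}_n$ when $p>n$, and for general $G$ when $p$ exceeds an unspecified bound.

We prove the conjecture for all $p \geq h$. For $p>h$ we also prove its scheme-theoretic refinement, which says that the relevant annihilator ideals are radical. For $\mathrm{SL}_n$ we determine the support varieties in every characteristic, confirming a conjecture of Cooper.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Support varieties}

Fix an algebraically closed field $\bk$ of characteristic $p>0$ and a simply-connected semisimple $\bk$-group $G$, which we identify with its Frobenius twist. We write $\fg$ for its Lie algebra, $\cN$ for its nilpotent cone, $h$ for its Coxeter number and $G_1$ for its first Frobenius kernel.

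When $p>h$, the algebra $\Ext^\bullet_{G_1}(\bk,\bk)$ is the coordinate ring $\cO(\cN)$. The \emph{support variety} $V_{G_1}(M)$ of a finite-dimensional $G$-module $M$ is then the support of the $\cO(\cN)$-module $\Ext^\bullet_{G_1}(M,M)$. For arbitrary $p$ it is a closed $G$-stable subset of $\{x \in \fg \mid x^{[p]}=0\}$; see~\cite[\S 2.2]{npv}.

\subsection{The Humphreys conjecture}

Our notation follows~\cite{ahr}. Thus $\bX \supset \bX^+$ are the sets of weights and of dominant weights, $\tilt(\lambda)$ is the indecomposable tilting module of highest weight $\lambda$, and $\Wf \subset W$ are the finite and affine Weyl groups. The set $\fW$ of minimal representatives for $\Wf \backslash W$ labels the dominant alcoves in $\R \otimes \bX$ for the $p$-dilated dot action. Lusztig's bijection~\cite{lusztig} attaches a nilpotent orbit $\scO_w$ to the two-sided cell of any $w \in W$. (Orbits are transported from $\C$ to $\bk$ by the Bala--Carter classification.) Humphreys~\cite{humphreys} conjectured that, for $p \geq h$,
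\begin{equation}
\label{eqn:conj}
V_{G_1}(\tilt(\lambda)) = \overline{\scO_w} \qquad \text{if $\lambda \in \bX^+$ is in the lower closure of the alcove of $w$.}
\end{equation}

The analogue for quantum groups is due to Bezrukavnikov~\cite{bezru}. For $G=\mathrm{SL}_n$, Cooper~\cite{cooper} conjectured~\eqref{eqn:conj} for all $p$ and proved it for $p=2$, and Hardesty~\cite{hardesty} proved it for $p>n$. For general $G$, Achar, Hardesty and Riche~\cite{ahr} proved the inclusion $\supset$ for $p>h$. They also proved equality for $p>N$, where $N$ is an unknown bound depending on the root system.

Achar and Hardesty later proved the \emph{relative} version of the conjecture, which concerns the support of $\Ext^\bullet_{G_1}(\bk,\tilt(\lambda))$, for all $p>h$~\cite{ah2}. They also proposed a \emph{scheme-theoretic} version, and proved it for $\mathrm{GL}_n$ with $p>n$~\cite{ah1}. The recent survey~\cite{ar} lists the original conjecture and the scheme-theoretic conjectures as known only in type $\mathbf{A}$ or for $p \gg 0$.

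\subsection{Main results}

We prove the original conjecture in its whole range.

\begin{thm}
\label{thm:main}
The equality~\eqref{eqn:conj} holds for every $G$ when $p \geq h$. It holds for every prime $p$ when $G=\mathrm{SL}_n$.
\end{thm}

The second result settles both scheme-theoretic conjectures~\cite[Conjectures~3.6 and~3.7]{ar}. We write $I(Z) \subset \cO(\cN)$ for the radical ideal of a closed subset $Z$.

\begin{thm}
\label{thm:scheme}
Assume that $p>h$, and let $\lambda$ and $w$ be as in~\eqref{eqn:conj}. The annihilator of $\Ext^\bullet_{G_1}(\tilt(\lambda),\tilt(\lambda))$ in $\cO(\cN)$ is $I(\overline{\scO_w})$. So is the annihilator of $\Ext^\bullet_{G_1}(\bk,\tilt(\lambda))$, unless this module is zero.
\end{thm}

Support varieties are constant on antispherical $p$-cells by~\cite[Theorem~7.7 and Lemma~8.2]{ahr}. As was observed in~\cite{ahr-conj}, the equality~\eqref{eqn:conj} therefore has the following consequence.

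\begin{cor}
If $p>h$, every antispherical Kazhdan--Lusztig cell is a union of $p$-cells.
\end{cor}

Outside type $\mathbf{A}$ we prove nothing for $p<h$. We also do not address the classification of $p$-cells conjectured in~\cite{ahr-conj}.

\subsection{Outline of the proof}

For $p>h$ we build on~\cite{ahr} and~\cite{ah2}. By the first paper, the problem is to bound the supports of certain \emph{parity objects} on the Springer resolution $\tcN$. By the second, their direct images on $\cN$ belong to a silting subcategory that can be built one orbit at a time.

The difficulty is that the direct image forgets part of a parity object. We therefore transfer a statement about morphisms from $\cN$ to $\tcN$, instead of a statement about supports: morphisms between silting objects extend from $G$-stable open subsets. This property passes to $\tcN$ by adjunction. It implies that any complex supported over a closed subset $Z$ is built from parity objects supported over $Z$. We apply this to the reduction modulo $p$ of an object from characteristic $0$, and obtain the missing upper bound.

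For Theorem~\ref{thm:scheme}, we show that the Jacobson--Morozov resolution of an orbit closure gives an object in the nonnegative part of the co-t-structure of~\cite{ah2}. This comes down to estimates of Weyl filtration dimensions for reductive centralizers.

The case $p=h$ occurs only in type $\mathbf{A}$. There we use a criterion in terms of characters, which does not depend on $p$.

\subsection{Contents}

Section~\ref{sec:silting} collects formal facts on silting subcategories. In Section~\ref{sec:support} we prove Theorem~\ref{thm:main} for $p>h$. Section~\ref{sec:wfd} contains the estimates that are used in Section~\ref{sec:ann} to prove Theorem~\ref{thm:scheme}. Section~\ref{sec:typeA} treats $\mathrm{SL}_n$ and completes the proof of Theorem~\ref{thm:main}.

\section{Silting subcategories and quotients}
\label{sec:silting}

\subsection{Definitions}

Let $\sD$ be a $\bk$-linear idempotent-complete triangulated category with finite-dimensional $\Hom$-spaces. A \emph{silting subcategory} is a full additive subcategory $\sS$, closed under direct summands, which generates $\sD$ as a thick subcategory and satisfies $\Hom(S,S'[i])=0$ for $S,S' \in \sS$ and $i>0$. Given such an $\sS$, put
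\[
\sD_{[a,b]} = \sS[-b] * \cdots * \sS[-a], \qquad \sD_{\geq a} = \bigcup_b \sD_{[a,b]}, \qquad \sD_{\leq b} = \bigcup_a \sD_{[a,b]},
\]
where $*$ denotes extensions. These classes are closed under extensions and direct summands, every object lies in some $\sD_{[a,b]}$, and $\Hom(\sD_{\geq a+1},\sD_{\leq a})=0$; see~\cite[\S 2]{ai} and~\cite[\S 2]{iy}.

We call a thick subcategory $\sK \subset \sD$ \emph{adapted} if it is generated by $\sK \cap \sS$. We denote the quotient functor by $Q : \sD \to \sD/\sK$.

\subsection{Adapted subcategories}

The ``only if'' part of the next statement is the usual silting reduction~\cite{bondarko,ai,iy}. We need the converse as well, so we give the full argument.

\begin{prop}
\label{prop:adapted}
A thick subcategory $\sK$ is adapted if and only if
\begin{equation}
\label{eqn:full}
\Hom(S,S'[i]) \to \Hom(QS,QS'[i]) \text{ is surjective for all $S,S' \in \sS$, $i \geq 0$.}
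\end{equation}
In this case:
\begin{enumerate}
\item
\label{it:adapted-1}
the same surjectivity holds with $S$ replaced by any $X \in \sD_{\geq 0}$;
\item
\label{it:adapted-2}
any morphism in $\sS$ that is killed by $Q$ factors through an object of $\sK \cap \sS$.
\end{enumerate}
\end{prop}

The converse rests on the following lemma.

\begin{lem}
\label{lem:lowest}
Any $X \in \sD_{[a,b]}$ fits into a distinguished triangle
\[
X' \to X \xrightarrow{u} S[-a] \xrightarrow{\delta} X'[1], \qquad X' \in \sD_{[a+1,b]}, \quad S \in \sS,
\]
with the following property. If $\sK$ satisfies~\eqref{eqn:full} and $S_1 \notin \sK$ is an indecomposable summand of $S$, then the component $QX \to QS_1[-a]$ of $Qu$ is nonzero.
\end{lem}

\begin{proof}
Choose the triangle so that $S$ has as few indecomposable summands as possible. Then $\delta$ is not split injective on any nonzero summand of $S[-a]$, since such a summand could be cancelled.

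Suppose that the component vanishes. Then the projection $QS[-a] \to QS_1[-a]$ equals $g \circ Q\delta$ for some $g : QX'[1] \to QS_1[-a]$. There is a triangle $Y \to X'[1] \to S''[-a] \to$ with $Y \in \sD_{\geq a+1}$ and $S'' \in \sS$. By~\eqref{eqn:full} for $i>0$, the morphism $g$ factors through $QS''[-a]$. By~\eqref{eqn:full} for $i=0$, it is then of the form $Q\tilde g$.

The restriction of $\tilde g \circ \delta$ to $S_1[-a]$ is an endomorphism which becomes the identity of a nonzero object in $\sD/\sK$. It is not nilpotent, so it is invertible. This contradicts the choice of the triangle.
\end{proof}

\begin{proof}[Proof of Proposition~{\rm\ref{prop:adapted}}]
Assume~\eqref{eqn:full}, and let $X \in \sK \cap \sD_{[a,b]}$. In Lemma~\ref{lem:lowest} we must have $S \in \sK$, and hence $X' \in \sK$. Induction on $b-a$ shows that $\sK$ is adapted.

Now assume that $\sK$ is adapted, so that $\sK \cap \sS$ is silting in $\sK$, and let $X \in \sD_{\geq 0}$. Since $\Hom(X,\sK_{\leq -1})=0$, any morphism from $X$ to an object of $\sK$ factors through an object of $\sK_{\geq 0}$. Hence any morphism $QX \to QS'[i]$ can be written as $Qf \circ (Qs)^{-1}$, where $s : Y \to X$ has cone $K \in \sK_{\geq 0}$. For $i \geq 0$ we have $\Hom(K[-1],S'[i])=0$, so $f$ factors through $s$. This proves~\eqref{it:adapted-1} and~\eqref{eqn:full}.

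Finally, a morphism $S \to S'$ killed by $Q$ factors through $\sK$, hence through $\sK_{\geq 0}$. It then factors through $\sK \cap \sS$, because $\Hom(\sK_{\geq 1},S')=0$.
\end{proof}

\begin{cor}
\label{cor:criterion}
Let $X \in \sD$. Suppose that for each indecomposable $S \in \sS$ there is an adapted $\sK$ with $S \notin \sK$ and $\Hom(QX,QS[i])=0$ for all $i>0$. Then $X \in \sD_{\geq 0}$.
\end{cor}

\begin{proof}
If $X \in \sD_{[a,b]}$ with $a<0$, then the object $S$ of Lemma~\ref{lem:lowest} is zero, and so $X \in \sD_{[a+1,b]}$.
\end{proof}

\section{Support of parity exotic sheaves}
\label{sec:support}

In Sections~\ref{sec:support}--\ref{sec:ann} we assume that $p>h$. We identify $\fg^*$ with $\fg$ by the Killing form.

\subsection{Reminder on parity objects}

Let $\pi : \tcN \to \cN$ be the Springer resolution, and let $t \in \Gm$ act on $\fg$ by $t^{-2}$. We write $\sD(X)=\Db\mathsf{Coh}^{G \times \Gm}(X)$, and all functors on these categories are derived. The twist $\la 1 \ra$ raises $\Gm$-weights by $1$ (it is written $\la -1 \ra$ in~\cite{ah2}), and we put $\{1\}=\la 1 \ra[1]$.

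Let $Z \subset \cN$ be closed and $G$-stable, with complement $U$. We denote by $\sD(\cN)_Z$ and $\sD(\tcN)_Z$ the subcategories of objects supported on $Z$ and on $\pi^{-1}(Z)$. The corresponding quotient categories are $\sD(U)$ and $\sD(\pi^{-1}U)$; see~\cite[\S 2]{ab}.

For $\mu \in \bX$, let $w_\mu$ be the shortest element of the coset $\Wf t_\mu$ in the extended affine Weyl group. Write $w_\mu=w\omega$ with $w \in \fW$ and $\ell(\omega)=0$, and put $\scO_{w_\mu}=\scO_w$. In~\cite[\S 3]{ahr}, indecomposable objects $\PEx_\mu \in \sD(\tcN)$ are constructed over any field. Direct sums of the objects $\PEx_\mu\{n\}$ are called \emph{parity objects}. We use the following facts from~\cite{ahr}.

\begin{enumerate}
\item[(E1)]
Parity objects form a silting subcategory of $\sD(\tcN)$. Their classes $[\PEx_\mu]$ form a $\Z[v,v^{-1}]$-basis of the Grothendieck group. This basis is unitriangular with respect to the basis of standard objects $[\Delta(\mu)]$, and the latter objects are defined over $\Z$ (Lemma~2.4 and Propositions~2.6 and~3.5).
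\item[(E2)]
There are self-adjoint endofunctors $\Psi_s$, indexed by the simple reflections of $W$, and autoequivalences $\mathscr{J}_\omega$, indexed by the elements of length $0$. These functors and the $\mathscr{J}_\omega^{-1}$ preserve parity objects. Each $\PEx_\mu$ is a direct summand of some $\Psi_{s_r} \cdots \Psi_{s_1}\mathscr{J}_\omega(\cO_\tcN)$ (\S\S 3.3--3.4).
\item[(E3)]
The support of $\Ext^\bullet_{\tcN}(\PEx_\mu,\PEx_\mu)$ (non-equivariant $\Ext$) contains $\overline{\scO_{w_\mu}}$, with equality in characteristic $0$ (Theorem~4.2, Proposition~4.3 and \S 8.5).
\item[(E4)]
For $T=\tilt(w_\mu \cdot 0)$ there are $\cO(\cN)$-linear isomorphisms
\[
\Ext^\bullet_{G_1}(T,T) \cong \Ext^\bullet_\tcN(\PEx_\mu,\PEx_\mu), \qquad \Ext^\bullet_{G_1}(\bk,T) \cong H^\bullet(\tcN,\PEx_\mu).
\]
The second one identifies $\Hom_G(\bk,T)$ with $\bigoplus_n \Hom_{\sD(\tcN)}(\cO_\tcN,\PEx_\mu\{n\})$ (Proposition~9.1 and its proof).
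\end{enumerate}
The support in (E3) is $\pi(\supp \PEx_\mu)$, because a complex is zero if and only if its identity morphism is zero.

\subsection{Silting complexes on \texorpdfstring{$\cN$}{N}}
\label{ss:silting-N}

For a nilpotent orbit $C$, put $\partial C=\overline{C} \smallsetminus C$ and $\cN_C=\cN \smallsetminus \partial C$, and let $\imath : C \to \cN_C$ be the inclusion.

Choose $x \in C$ and an associated cocharacter $\phi$, and let $\fg=\bigoplus \fg(i)$ be the corresponding grading. The centralizer $K$ of $\phi$ in $G^x$ is a Levi factor of $G^x$, and $p$ does not divide $|K/K^\circ|$. The stabilizer of $x$ in $G \times \Gm$ is $\Gm \ltimes G^x$, where $\Gm$ is embedded by $t \mapsto (\phi(t),t)$. So a $K$-module, on which $\Gm$ and the unipotent radical act trivially, defines an equivariant vector bundle on $C$. The \emph{tilting vector bundles} are those that come from $K$-modules whose restriction to $K^\circ$ is tilting.

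\begin{thm}[Achar--Hardesty]
\label{thm:ah}
There is a silting subcategory $\sS(\cN) \subset \sD(\cN)$ with the following properties.
\begin{enumerate}
\item
It contains $\pi_*\cE$ for every parity object $\cE$. In particular, it contains $\cO_\cN$.
\item
Its indecomposable objects are the $\cS(C,\cT)\{n\}$, where $C$ is an orbit, $\cT$ is an indecomposable tilting vector bundle on $C$, and $n \in \Z$. The object $\cS(C,\cT)$ has support $\overline{C}$, and its restriction to $\cN_C$ is $\imath_*\cT$.
\end{enumerate}
\end{thm}

The first property belongs to the ``supportive'' silting subcategory of~\cite{ah1}, and the second to the ``orbitwise'' one of~\cite[\S 6]{ah2}. The two subcategories are shown to coincide in~\cite[\S 7]{ah2}.

\begin{lem}
\label{lem:adapted-N}
For every closed $G$-stable $Z \subset \cN$, the subcategory $\sD(\cN)_Z$ is adapted.
\end{lem}

\begin{proof}
We argue by induction on the number of orbits in $Z$. Let $C$ be open in $Z$, and put $Z'=Z \smallsetminus C$. The quotient $\sD(\cN)_Z/\sD(\cN)_{Z'}$ consists of the complexes on $\cN \smallsetminus Z'$ supported on $C$. It is generated by direct images of vector bundles on $C$, and hence by the objects $\imath_*\cT\{n\}$. These are the images of the $\cS(C,\cT)\{n\}$.
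\end{proof}

\subsection{Passing to the Springer resolution}

The next proposition is the key step.

\begin{prop}
\label{prop:adapted-Spr}
For every closed $G$-stable $Z \subset \cN$, the subcategory $\sD(\tcN)_Z$ is generated by the parity objects that it contains.
\end{prop}

\begin{proof}
Put $U=\cN \smallsetminus Z$. By Proposition~\ref{prop:adapted}, we must show that
\begin{equation}
\label{eqn:restr}
\Hom_{\sD(\tcN)}(\cE,\cE'[i]) \to \Hom_{\sD(\pi^{-1}U)}(\cE,\cE'[i])
\end{equation}
is surjective for all parity objects $\cE,\cE'$ and all $i \geq 0$. By (E2) we may assume that $\cE=\Psi_{s_r} \cdots \Psi_{s_1}\mathscr{J}_\omega(\cO_\tcN)$.

We claim that the functors in (E2) preserve $\sD(\tcN)_Z$. For a finite simple reflection $s$, the functor $\Psi_s$ is composed of twists by line bundles and of direct and inverse images along morphisms over $\fg$, so the claim is clear. The action of the extended braid group is generated by twists by line bundles and by cones of morphisms between these $\Psi_s$ and shifts of the identity. So this action also preserves $\sD(\tcN)_Z$. Finally, the $\mathscr{J}_\omega$ are part of this action, and the remaining $\Psi_s$ are conjugates of the finite ones under it; see~\cite[\S 3.3]{ahr}.

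It follows that these functors, and their adjunctions, descend to the quotient $\sD(\pi^{-1}U)$. Put $\cE''=\mathscr{J}_\omega^{-1}\Psi_{s_1} \cdots \Psi_{s_r}(\cE')$, which is a parity object. Adjunction identifies~\eqref{eqn:restr} with the same map for the pair $(\cO_\tcN,\cE'')$, and then with
\[
\Hom_{\sD(\cN)}(\cO_\cN,\pi_*\cE''[i]) \to \Hom_{\sD(U)}(\cO_U,\pi_*\cE''[i]).
\]
Both $\cO_\cN$ and $\pi_*\cE''$ lie in $\sS(\cN)$. So this map is surjective, by Lemma~\ref{lem:adapted-N} and Proposition~\ref{prop:adapted}.
\end{proof}

\subsection{The upper bound}

We now use unitriangularity in the Grothendieck group, in the way that~\cite[\S 7]{ah1} does for $\mathrm{GL}_n$.

\begin{thm}
\label{thm:support}
For all $\mu \in \bX$ we have $\pi(\supp \PEx_\mu)=\overline{\scO_{w_\mu}}$.
\end{thm}

\begin{proof}
Put $Z=\overline{\scO_{w_\mu}}$. By (E3) it suffices to show that $\PEx_\mu \in \sD(\tcN)_Z$.

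Let $R=\Z_{(p)}$. The weighted Dynkin diagram of $\scO_{w_\mu}$ defines a grading of $\fg_R$, a parabolic subgroup $P_R$, and a proper morphism $G_R \times^{P_R} \fg_{R,\geq 2} \to \fg_R$. Its image $Z_R$ is closed. The geometric fibers of $Z_R$ are the closures of the orbit in characteristics $0$ and $p$; see~\cite{premet} and~\cite[\S 8]{jantzen-nilp}.

Consider the specialization map from the Grothendieck group of $\sD(\tcN_\Q)$ to that of $\sD(\tcN)$. It is computed by extending to $\tcN_R$ and applying $\bk \otimes^L_R(-)$. It is well defined because this operation sends torsion sheaves to the zero class. Let $c$ be the specialization of $[\PEx^\Q_\mu]$. Since the classes $[\Delta(\nu)]$ specialize to themselves, (E1) shows that the coefficient of $[\PEx_\mu]$ in $c$ is $1$.

On the other hand, each cohomology sheaf of $\PEx_\mu^\Q$ extends to an $R$-flat equivariant coherent sheaf on $\tcN_R$. The support of this extension is the closure of its generic fiber, so it lies over $Z_R$ by (E3). Thus $c$ is the class of an object of $\sD(\tcN)_Z$. By Proposition~\ref{prop:adapted-Spr}, $c$ is a linear combination of classes $[\PEx_\nu]$ with $\PEx_\nu \in \sD(\tcN)_Z$. The weight $\mu$ must be one of these $\nu$.
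\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{thm:main}} for $p>h$]
The variety $V_{G_1}(\tilt(\lambda))$ depends only on the alcove whose lower closure contains $\lambda$~\cite[\S 8.2]{ahr}. So we may take $\lambda=w_\mu \cdot 0$, and apply (E4) and Theorem~\ref{thm:support}.
\end{proof}

\section{Bounds on Weyl filtration dimensions}
\label{sec:wfd}

\subsection{Two general bounds}

Let $H$ be a connected reductive group over $\bk$. Tilting modules form a silting subcategory of $\Db\mathsf{Rep}(H)$. For a complex $M$, we write $\wfd M \leq n$ if $M \in \Db\mathsf{Rep}(H)_{\geq -n}$, that is, if $M$ is represented by a bounded complex of tilting modules in degrees $\geq -n$. For modules this is the usual Weyl filtration dimension. The condition is stable under extensions and direct summands, and Weyl modules satisfy it with $n=0$. Moreover $\wfd M[1]=\wfd M+1$ and $\wfd(M \otimes M') \leq \wfd M+\wfd M'$.

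For a dominant weight $\lambda$ of $H$, put
\[
d(\lambda)=\sum_{\alpha>0} n_\alpha, \qquad n_\alpha=\left\lfloor \frac{\la \lambda+\rho,\alpha^\vee \ra-1}{p} \right\rfloor .
\]
If $H$ is quasi-simple and simply laced, we give the roots square length $2$ and put $c(\lambda)=|\lambda+\rho|^2-|\rho|^2$. The first bound below is well known~\cite{fp,parker}.

\begin{lem}
\label{lem:wfd}
We have $\wfd \irr(\lambda) \leq d(\lambda)$. In the simply-laced case we also have $\wfd \irr(\lambda) \leq c(\lambda)/2p$.
\end{lem}

\begin{proof}
Both bounds are nonnegative. By induction, it suffices to show that each drops by at least $1$ when $\lambda$ is replaced by the highest weight $\mu$ of a composition factor of the radical of the Weyl module. Such a $\mu$ is strongly linked to $\lambda$~\cite[II.6.13]{jantzen}.

For any weight, the formula for $d$ gives the minimum of the function $d(A)$ of~\cite[II.6.6]{jantzen} over the alcoves $A$ whose closure contains that weight. A reflection that lowers the weight lowers each $d(A)$. Hence $d(\mu)<d(\lambda)$.

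For the second bound, we have $\mu+\rho \in \Wf(\lambda+\rho)+p\Z\Phi$, so $c(\mu) \equiv c(\lambda)$ modulo $2p$. Also $c(\mu)<c(\lambda)$, since $\mu<\lambda$ and both weights are dominant.
\end{proof}

\subsection{Simply-laced groups}

\begin{lem}
\label{lem:koszul}
Let $G$ be quasi-simple and simply laced. Let $P \subset G$ be a parabolic subgroup and $\fv \subset \fg$ a $P$-submodule. Then $\wfd R\Ind_P^G \Sym^m(\fv^*) \leq 2m$ for all $m \geq 0$.
\end{lem}

\begin{proof}
By a theorem of Kostant~\cite[Theorem~5]{kostant}, the eigenvalues of the Casimir operator on $\bigwedge^j \fg_\C$ are at most $j$, in the normalization where it acts by $1$ on $\fg_\C$. In our notation, this gives $c(\mu) \leq 2hj$ for every weight $\mu$ of $\bigwedge^j \fg$.

Let $B \subset P$ be a Borel subgroup. By strong linkage, the composition factors $\irr(\lambda)$ of $R^\bullet\Ind_B^G(\mu)$ satisfy $c(\lambda) \leq c(\mu)$. So Lemma~\ref{lem:wfd} gives
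\begin{equation}
\label{eqn:wedge}
\wfd R\Ind_P^G \textstyle\bigwedge^j E \leq j \qquad \text{for any $P$-submodule $E \subset \fg^*$.}
\end{equation}
In particular, $\wfd \bigwedge^j \fg^* \leq j$.

For $a \geq 1$, the Koszul complex resolves $\Sym^a \fg^*$ by the modules $\Sym^{a-j}\fg^* \otimes \bigwedge^j \fg^*$, $1 \leq j \leq a$, placed in degrees $1-j$. By induction we get $\wfd \Sym^a \fg^* \leq 2a$.

Finally, $\Sym^m(\fv^*)$ is resolved by the modules $\Sym^{m-j}\fg^* \otimes \bigwedge^j \fv^\perp$, placed in degrees $-j$. By the tensor identity and~\eqref{eqn:wedge}, the $j$-th term contributes at most $2(m-j)+j+j=2m$.
\end{proof}

\subsection{Reductive centralizers}

Let $G$ be quasi-simple, and let $x \in \cN$. Let $\phi$ and $K$ be as in~\S\ref{ss:silting-N}, put $H=K^\circ$, and choose a maximal torus $T_H \subset H$. Let $\Pi$ be the convex hull of the $T_H$-weights of $\fg$, and let $\Lambda$ be the lattice that they generate.

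\begin{prop}
\label{prop:estimate}
Let $e \in \Z_{\geq 0}$. Assume either that $x \neq 0$, or that $G$ is not simply laced and $e$ is even. Then $d(\lambda) \leq e$ for every dominant weight $\lambda$ of $H$ in $\Lambda \cap \frac{e}{2}\Pi$.
\end{prop}

\begin{proof}
\emph{Classical types.} We pass to $\mathrm{GL}(V)$, $\mathrm{SO}(V)$ or $\mathrm{Sp}(V)$. Then $H$ is a product of groups $\mathrm{GL}_r$, $\mathrm{SO}_r$ and $\mathrm{Sp}_r$, where $r$ runs over the multiplicities of the Jordan blocks of $x$~\cite[\S 3]{jantzen-nilp}. We always have $r \leq p$. (In type $\mathbf{D}$ this uses $x \neq 0$.) In the standard coordinates, the weights of $\fg$ are integral and have $\ell^1$-norm at most $2$. So it suffices to prove that $d(\lambda) \leq \sum_i |\lambda_i|$ for each factor.

Put $f(a,t)=\lceil (a-t)/p \rceil$, so that $n_\alpha=f(\la \lambda,\alpha^\vee \ra,p-\la \rho,\alpha^\vee \ra)$. The function $f$ is nondecreasing in $a$, nonincreasing in $t$, and subadditive. For an integer $a \geq 0$, the numbers $f(a,0),\dots,f(a,p-1)$ are nonnegative and have sum $a$.

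For $\mathrm{GL}_r$, put $a_i=\max(\lambda_i,0)$ and $b_i=\max(-\lambda_i,0)$. For $i<j$ we have $p-(j-i) \geq (r-j)+i$, and hence
\[
n_{\epsilon_i-\epsilon_j} \leq f(a_i,r-j)+f(b_j,i).
\]
Summing over $i<j$ gives $d(\lambda) \leq \sum a_i+\sum b_j$.

For $\mathrm{SO}_r$ and $\mathrm{Sp}_r$, put $m=\lfloor r/2 \rfloor$. Then $p \geq 2m+1$ and $\rho_i \leq m+1-i$. After applying a diagram automorphism if necessary, all $\lambda_i$ are nonnegative. For $i<j$, the coroot $\epsilon_i-\epsilon_j$ contributes at most $f(\lambda_i,p-j+i)$. For $i \leq j$ we have $p-\rho_i-\rho_j \geq i+j-1$, so $\epsilon_i+\epsilon_j$ contributes at most $f(\lambda_i,j)+f(\lambda_j,i-1)$. A coroot $\epsilon_i$ obeys the same bound as $2\epsilon_i$. For fixed $i$, the second arguments that occur with $\lambda_i$ are
\[
0,\dots,i-1, \qquad i,\dots,m, \qquad p-m+i,\dots,p-1,
\]
each at most once. They are distinct, so $d(\lambda) \leq \sum \lambda_i$.

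\smallskip
\emph{Exceptional types, $x \neq 0$.} Put $\eta=17,11,7,5,2$ in types $\mathbf{E}_8,\mathbf{E}_7,\mathbf{E}_6,\mathbf{F}_4,\mathbf{G}_2$ respectively. Let $2\rho^\vee$ be the sum of the positive coroots of $H$. We claim that
\begin{equation}
\label{eqn:height}
\la \beta,2\rho^\vee \ra \leq 2\eta \qquad \text{for all $\beta \in \Pi$.}
\end{equation}
We can take for $T_H$ the connected center of a Levi subgroup in which $x$ is distinguished. The character of $\mathrm{Lie}(H)$ is $\ch \fg(0)-\ch \fg(2)$~\cite[\S 5]{jantzen-nilp}. So the roots and coroots of $H$, and the polytope $\Pi$, are the same as over $\C$. Over $\C$, the cocharacter $2\rho^\vee$ is associated with a principal nilpotent element of $H$. That element is centralized by $\phi$, so it is not distinguished in $\fg$. By the tables of weighted Dynkin diagrams~\cite[\S 8.4]{cm}, the largest weight on $\fg$ of the cocharacter of a non-distinguished orbit is $34,22,14,10,3$ respectively. (These values are attained by the orbits $E_7,E_6,D_5,B_3,\tilde A_1$.) This proves~\eqref{eqn:height}.

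It follows that $\sum_{\alpha>0}\la \lambda,\alpha^\vee \ra \leq \eta e$. Applying~\eqref{eqn:height} to the highest roots of $H$, we also see that the heights $t_\alpha=\la \rho,\alpha^\vee \ra$ are at most $\eta$. Since $\la \lambda,\alpha^\vee \ra \geq pn_\alpha+1-t_\alpha$ and $p \geq \eta$, we have
\[
\eta n_\alpha \leq \la \lambda,\alpha^\vee \ra+\delta_\alpha, \qquad \text{where } \delta_\alpha=\max(0,t_\alpha+\eta-p-1).
\]
If $p \geq 2\eta-1$, all $\delta_\alpha$ vanish and we are done.

The only other cases are $\mathbf{E}_8$ with $p=31$ and $\mathbf{E}_7$ with $p=19$. There $\delta_\alpha$ is $2$ if $t_\alpha=\eta$, is $1$ if $t_\alpha=\eta-1$, and is $0$ otherwise. As $H$ has rank at most $7$, at most one of its simple factors has a coroot of height $\geq 10$. In that factor there is one coroot of maximal height, and at most two of the next height. Hence $\eta d(\lambda) \leq \eta e+4$, which gives $d(\lambda) \leq e$.

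\smallskip
In the remaining cases $x=0$ and $e=2m$. The function $d$ is nonincreasing in $p$, so we may take $p=h+1$. We may also assume that $m \geq 1$.

\smallskip
\emph{Type $\mathbf{G}_2$, $p=7$.} The positive coroots have heights $1,1,2,3,4,5$, and their values on $\lambda$ are $a$, $b$, $a+b$, $a+2b$, $a+3b$, $2a+3b$. Here $2a+3b \leq 3m$. Pairing $a$ with $a+3b$, and $a+b$ with $a+2b$, we find
\[
d(\lambda) \leq \frac{3m+4}{7}+2 \cdot \frac{3m+3}{7}+\frac{m}{7}<2m+1.
\]

\smallskip
\emph{Type $\mathbf{F}_4$, $p=13$.} Write $\lambda+\rho=(y_1,y_2,y_3,y_4)$ in the usual coordinates, in which $\rho=\frac12(11,5,3,1)$. Then $2y_1 \leq 2m+11$ and $y_2+y_3+y_4 \leq m+\frac92$. The values of the positive coroots on $\lambda+\rho$ are:
\begin{itemize}
\item $2y_1$;
\item seven pairs $y_1 \pm z$, with $z \in \{y_2,y_3,y_4,y_2 \pm y_3 \pm y_4\}$;
\item nine values $2y_i$ and $y_i \pm y_j$ with $2 \leq i<j \leq 4$ or $2 \leq i \leq 4$ respectively for the pairs and the doubles, whose sum is $6y_2+4y_3+2y_4 \leq 6m+22$.
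\end{itemize}
Hence $d(\lambda) \leq D+d'$, where
\[
D=\left\lfloor \frac{2m+10}{13} \right\rfloor+7\left\lfloor \frac{2m+9}{13} \right\rfloor
\]
and $d' \leq \lfloor 6m/13 \rfloor+1$ is the contribution of the last nine values. For $m \geq 19$ this gives $d(\lambda) \leq (22m+86)/13<2m+1$.

For $m \leq 10$ we have $2y_2 \leq 25$ and $y_2+y_3 \leq 14$, and the other seven of the nine values are at most $13$. So $d' \leq 2$ in this range. We obtain the following bounds.
\[
\begin{array}{c|cccccccc}
m & 5\text{--}7 & 8 & 9,10 & 11,12 & 13,14 & 15 & 16,17 & 18 \\ \hline
D & 8 & 9 & 16 & 16 & 16 & 24 & 24 & 24 \\
d' \leq & 2 & 2 & 2 & 6 & 7 & 7 & 8 & 9
\end{array}
\]
These suffice except for $m=15$, where we must exclude $d(\lambda)=31$. In that case each of the seven pairs would contribute $3$. This forces $2y_1=41$ and $y_1+z \equiv 1 \pmod{13}$ for each $z$. Then $y_2>y_3>y_4>0$ are congruent modulo $13$, so $y_2>26$, which is impossible.

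Finally, let $m \leq 4$. Every coroot has value at most $2m$ on $\lambda$. So $n_\alpha \leq 1$, and $n_\alpha=0$ unless $\alpha^\vee$ has height at least $14-2m$. For $m=1,2,3,4$ there are respectively $0,2,4,8$ such coroots.
\end{proof}

\section{Annihilators}
\label{sec:ann}

In this section $G$ is quasi-simple, except in the proof of Theorem~\ref{thm:scheme}.

\subsection{Weights in cohomology}

The following lemma is proved by the standard local cohomology argument, as in~\cite{teleman}.

\begin{lem}
\label{lem:cone}
Let a torus act linearly on $V$, with all weights of $V^*$ in an open half-space. Let $X \to V$ be an equivariant projective morphism, with $X$ smooth. Then every weight of $H^\bullet(X,\cO_X)$ lies in the convex cone spanned by the weights of $V^*$.
\end{lem}

\begin{proof}
A weight outside the cone is negative on some cocharacter that is positive on all weights of $V^*$. So it suffices to treat the torus $\Gm$, acting on $V^*$ with positive weights.

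Every point of $X$ then has a limit as $t \to \infty$. The Bia{\l}ynicki-Birula decomposition~\cite{bb} gives a filtration of $X$ by closed subsets, whose successive differences $X_a$ are affine bundles over the components $Z_a$ of the fixed locus. The weights on the direct image of $\cO_{X_a}$ to $Z_a$ are nonnegative. The weights on the normal bundle $N_a$ of $X_a$ are positive along $Z_a$.

The local cohomology sheaf of $\cO_X$ along $X_a$ has an exhaustive filtration with subquotients $\det N_a \otimes (\Sym^n N_a^*)^*$. So all weights in the cohomology with supports in $X_a$ are nonnegative, and the lemma follows.
\end{proof}

\subsection{Resolutions of orbit closures}

Let $C$ be a nilpotent orbit, and let
\[
\sigma : Y=G \times^P \fg_{\geq 2} \to \cN
\]
be the Jacobson--Morozov resolution of $\overline{C}$. It is projective, has image $\overline{C}$, and is an isomorphism over $C$~\cite[\S 8.8]{jantzen-nilp}. Put $\cF_C=\sigma_*\cO_Y \in \sD(\cN)$.

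\begin{prop}
\label{prop:F}
We have $\cF_C \in \sD(\cN)_{\geq 0}$ with respect to $\sS(\cN)$.
\end{prop}

\begin{proof}
Fix an orbit $C'$, with inclusion $\imath : C' \to \cN_{C'}$. Let $\cG=\imath_*\cT\{n\}$, where $\cT$ is a tilting vector bundle on $C'$. Call an object $\cM \in \sD(\cN_{C'})$ \emph{good} if $\Hom(\cM,\cG[i])=0$ for all $i>0$. By Corollary~\ref{cor:criterion} and Lemma~\ref{lem:adapted-N}, it suffices to show that the restriction of $\cF_C$ is good. We choose $x \in C'$ and use the notation $\phi,K,H,T_H,\Pi,\Lambda$ introduced above.

We first observe that, for a bounded complex $M$ of $K$-modules,
\begin{equation}
\label{eqn:good}
\wfd(M|_H) \leq e \quad \Longrightarrow \quad \imath_*M\la e \ra \text{ is good.}
\end{equation}
Indeed, $M$ is a direct summand of $\Ind_H^K M$, which is represented by a complex of tilting $K$-modules in degrees $\geq -e$. So $\imath_*M\la e \ra$ is a summand of an iterated extension of objects $\imath_*\cT'\{e\}[-a]$ with $a \geq 0$. These objects are restrictions of objects of $\sS(\cN)[-a]$, and $\cG$ is the restriction of an object of $\sS(\cN)$. They are therefore good, by Lemma~\ref{lem:adapted-N} and~\eqref{eqn:full}.

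Suppose first that $x=0$ and that $G$ is simply laced. Represent $\cF_C$ by a bounded complex of graded $\cO(\cN)$-modules. Its part in degrees $>n$ has no nonzero morphism to any cohomological shift of $\cG$. The quotient by this part is an iterated extension of the objects $\imath_*\bigl(R\Ind_P^G \Sym^m \fg_{\geq 2}^*\bigr)\la 2m \ra$. These are good by Lemma~\ref{lem:koszul} and~\eqref{eqn:good}.

In all other cases we show that each sheaf $\cM=R^j\sigma_*\cO_Y$ is good. This suffices, because $j \geq 0$. Let $\cI$ be the ideal sheaf of $C'$. By the Artin--Rees lemma, $\cG$ is resolved by complexes supported termwise on $C'$, and any morphism $\cM \to \cG[i]$ factors through $\cM/\cI^a\cM$ for some $a$; compare~\cite[\S 2]{ab}. This quotient has a finite filtration with subquotients $\imath_*L\la e \ra$, where $L$ is a simple $K$-module. By~\eqref{eqn:good}, Lemma~\ref{lem:wfd} and Proposition~\ref{prop:estimate}, it is enough to prove the following for each such subquotient: $e \geq 0$, the integer $e$ is even if $x=0$, and the $T_H$-weights of $L$ lie in $\Lambda \cap \frac e2 \Pi$.

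The torus $\Gm \times T_H$ of the stabilizer of $x$ acts on $\fg$. Choose a stable complement $V$ to $[x,\fg]$. Since $[x,\fg] \supset \fg(i)$ for $i>0$~\cite[Proposition~5.8]{jantzen-nilp}, the weights of $V^*$ have the form $(i,\beta)$ with $i \geq 2$ and $\beta \in \Pi$.

Put $S=x+V$. The action map $G \times S \to \fg$ is smooth at $(1,x)$, and hence everywhere, because $\Gm$ contracts $S$ to $x$. Therefore $Y_S=Y \times_\fg S$ is smooth, restriction to $S$ is exact on equivariant sheaves, and $\Gamma(S,\cM|_S)=H^j(Y_S,\cO)$. So for each weight $\lambda$ of $L$, the pair $(e,\lambda)$ is a weight of $H^j(Y_S,\cO)$.

Lemma~\ref{lem:cone} now gives $e \geq 0$ and $\lambda \in \frac e2 \Pi$. We have $\lambda \in \Lambda$ because $T_H$ acts on $Y_S$ through the adjoint group. If $x=0$, then $\Gm$ acts on $Y$ through $t \mapsto t^2$, so $e$ is even.
\end{proof}

\subsection{Proof of the scheme-theoretic conjectures}

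\begin{prop}
\label{prop:ann}
Let $\cS \in \sS(\cN)$ be supported on a closed $G$-stable subset $Z$. Then any morphism $\xi : \cO_\cN \to \cS$ in $\sD(\cN)$, regarded as an element of $H^0(\cN,\cS)$, is annihilated by $I(Z)$.
\end{prop}

\begin{proof}
We argue by induction on $Z$, the case $Z=\varnothing$ being trivial. We may assume that $\cS=\cS(C,\cT)\{n\}$ and $Z=\overline{C}$. Let $u : \cO_\cN \to \cF_C$ be the unit. It is the section $1 \in \Gamma(Y,\cO_Y)$, so it is annihilated by $I(\overline{C})$.

Over $\cN_C$ we have $\cS=\imath_*\cT\{n\}$ and $\cF_C=\imath_*\cO_C$. By adjunction, the restriction of $\xi$ to $\cN_C$ factors through the restriction of $u$. By Propositions~\ref{prop:F} and~\ref{prop:adapted}\eqref{it:adapted-1}, the resulting morphism extends to a morphism $g : \cF_C \to \cS$ on $\cN$. The class $g \circ u$ is annihilated by $I(\overline{C})$.

The difference $\xi-g \circ u$ vanishes on $\cN_C$. By Proposition~\ref{prop:adapted}\eqref{it:adapted-2}, it factors through an object of $\sS(\cN)$ supported on $\partial C$. By induction it is annihilated by $I(\partial C)$, which contains $I(\overline{C})$.
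\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{thm:scheme}}]
By the K\"unneth formula we may assume that $G$ is quasi-simple. Put $T=\tilt(\lambda)$ and $Z=\overline{\scO_w}$. As in~\cite[\S 7]{ah1}, decompose $T^* \otimes T=\bigoplus_a T_a$ into indecomposable tilting modules. Then
\[
\Ext^\bullet_{G_1}(T,T)=\bigoplus_a \Ext^\bullet_{G_1}(\bk,T_a).
\]
This module has support $Z$, by Section~\ref{sec:support}. So its annihilator is contained in $I(Z)$.

The unit of this algebra is a sum of elements $\xi_a \in \Hom_G(\bk,T_a)$. If $\xi_a \neq 0$, then $T_a=\tilt(w_\mu \cdot 0)$ for some $\mu$. By (E4), $\xi_a$ is then a sum of morphisms $\cO_\cN \to \pi_*\PEx_\mu\{n\}$, and $\pi_*\PEx_\mu$ is supported on $Z$. Proposition~\ref{prop:ann} shows that $I(Z)$ annihilates each $\xi_a$. Hence it annihilates the unit, and so the whole algebra.

Finally, $\Ext^\bullet_{G_1}(\bk,T)$ is a module over this algebra, so it is also annihilated by $I(Z)$. If it is nonzero, its support is $Z$ by~\cite[Theorem~8.1]{ah2}.
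\end{proof}

\section{Type \texorpdfstring{$\mathbf{A}$}{A} in arbitrary characteristic}
\label{sec:typeA}

In this section $G=\mathrm{SL}_n$ and $p$ is any prime. We follow the strategy of~\cite{hardesty}, which uses Levi subgroups for the lower bound and the weak order for the upper bound. We carry out both steps in the Hecke algebra, where the size of $p$ plays no role.

\subsection{A character criterion}

Let $\varepsilon$ be the sign character of $W$. The antispherical module $\Q_\varepsilon \otimes_{\Q[\Wf]} \Q[W]$ has standard, Kazhdan--Lusztig and $p$-canonical bases $N_y$, $\uN_y$ and $\puN_y$, indexed by $y \in \fW$. We embed it in $\Q[W]$ by $N_y \mapsto \sum_{u \in \Wf} \varepsilon(u)uy$.

Let $\lambda_0$ be a weight in the closure of the fundamental alcove, with stabilizer $W_J$. The dominant weights in its orbit are the $w \cdot \lambda_0$, where $w \in \fW$ is maximal in $wW_J$. Such a weight lies in the lower closure of the alcove of $w$. The character formula of Riche and Williamson~\cite[Theorem~1.6]{rw}, which holds for all $p$, says that for two such elements $w,y$ the multiplicity of $\coweyl(y \cdot \lambda_0)$ in $\tilt(w \cdot \lambda_0)$ is the coefficient of $N_y$ in $\puN_w$.

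Every nilpotent orbit contains a regular nilpotent element $x_L$ of some standard Levi subgroup $L$. Let $W_L \subset W$ be the affine Weyl group of $L$, and let
\[
\theta_L : \Q[W] \to \Q_\varepsilon \otimes_{\Q[W_L]} \Q[W]
\]
be the projection. This map does not depend on $p$.

\begin{lem}
\label{lem:levi}
Let $T=\bigoplus_i \tilt(w_i \cdot \lambda_0)$, where each $w_i \in \fW$ is maximal in $w_iW_J$. Then $x_L \in V_{G_1}(T)$ if and only if $\theta_L\bigl(\sum_i \puN_{w_i}\bigr) \neq 0$.
\end{lem}

\begin{proof}
Let $W$ act on $\bX$ by the $p$-dilated action without the shift by $\rho$, and put $R=\Q_\varepsilon \otimes_{\Q[W_L]} \Q[\bX]$. This is a module over the ring of characters of $L$. It has a basis consisting of the $e^{\mu+\rho}$, where $\mu$ runs over the set $C_L$ of weights in the fundamental alcove of $L$. Let $A$ and $A_L$ be the alternating sums of $e^\rho$ over the finite Weyl groups of $G$ and of $L$. We claim that
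\begin{equation}
\label{eqn:fusion}
x_L \in V_{G_1}(T) \quad \Longleftrightarrow \quad A_L \ch T \neq 0 \text{ in $R$.}
\end{equation}
If $C_L$ is empty, then $R=0$ and $x_L^{[p]} \neq 0$, so both sides are false.

Otherwise, $T|_L$ is a direct sum of indecomposable tilting $L$-modules $\tilt_L(\mu)$. We use the compatibility of support varieties with restrictions, direct sums and tensor products~\cite[\S 2.2]{npv}. If $\mu \in C_L$, then $\tilt_L(\mu)$ has dimension prime to $p$, so its support variety contains $x_L$. If $\mu \notin C_L$, then on some simple factor of $L$ we can write $\mu=\mu'+\mu''$, with $\mu''$ dominant and $\mu'$ dominant on the upper wall of the fundamental alcove. On this factor, $\tilt(\mu)$ is a summand of $\coweyl(\mu') \otimes \tilt(\mu'')$. The support variety of $\coweyl(\mu')$ contains no regular nilpotent element~\cite[Theorem~6.2.1]{npv}, so that of $\tilt_L(\mu)$ does not contain $x_L$.

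On the other hand, by~\cite{gm} the image of $A_L \ch \tilt_L(\mu)$ in $R$ is a positive multiple of $e^{\mu+\rho}$ if $\mu \in C_L$, and is zero otherwise. This proves~\eqref{eqn:fusion}.

Next, $A=A_L \cdot \prod(1-e^{-\alpha})$, where the product is over the positive roots that are not roots of $L$. We grade $R$ by a coweight that vanishes on the roots of $L$ and is positive on the other positive roots. The product has leading term $1$, so it acts injectively on $R$. Hence we may replace $A_L$ by $A$ in~\eqref{eqn:fusion}.

Finally, consider the map $\Q[W] \to \Q[\bX]$ given by $y \mapsto e^{y(\lambda_0+\rho)}$. The element $\sum_i \puN_{w_i}$ is right $W_J$-invariant, and by the character formula its image is $|W_J| \cdot A \ch T$. The map identifies the right $W_J$-invariants in $\Q[W]$ with the span of the orbit of $\lambda_0+\rho$. As left $W$-modules, these are direct summands of $\Q[W]$ and of $\Q[\bX]$ respectively. The lemma follows.
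\end{proof}

Now let $\lambda$ and $w$ be as in~\eqref{eqn:conj}, and write $\puN_w=\sum_y c_y\uN_y$. By~\cite[Proposition~4.2]{jw}, the $c_y$ are nonnegative integers, $c_w=1$, and there is a prime $\ell>n$ such that ${}^\ell\uN_y=\uN_y$ whenever $c_y \neq 0$. We apply Lemma~\ref{lem:levi} to $\tilt(\lambda)$ in characteristic $p$, and to $\bigoplus_y \tilt(y \cdot 0)^{\oplus c_y}$ in characteristic $\ell$. It gives the same condition in both cases. Since~\eqref{eqn:conj} holds in characteristic $\ell$, we obtain
\begin{equation}
\label{eqn:union}
V_{G_1}(\tilt(\lambda))=\bigcup_{c_y \neq 0} \overline{\scO_y} \supset \overline{\scO_w}.
\end{equation}

\subsection{The upper bound}

We shift by $\rho$ and rescale, so that the walls of the alcoves are the hyperplanes $z_i-z_j \in \Z$. Take $z$ in the alcove of $w$, so that $z_1>\dots>z_n$. Define a partial order on $\{1,\dots,n\}$ by $i \prec j$ if $z_i-z_j>1$. Let $m_r$ be the largest cardinality of a union of $r$ chains. Shi's description of the cells (\cite{shi}, see also~\cite[\S 4]{hardesty}) gives
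\begin{equation}
\label{eqn:shi}
\overline{\scO_w}=\{x \in \cN \mid \dim\ker x^r \geq m_r \text{ for all $r \geq 1$}\}.
\end{equation}
Moreover, let $w_I$ be the longest element of a finite standard parabolic subgroup $W_I \cong \prod_i \mathfrak{S}_{b_i}$, with $\sum b_i=n$. Then the Jordan type of $\scO_{w_I}$ is the transpose of the partition $(b_i)$.

\begin{lem}
\label{lem:upper}
If $c_y \neq 0$, then $\scO_y \subset \overline{\scO_w}$.
\end{lem}

\begin{proof}
Fix $r$, and let $E$ be a union of $r$ chains with $|E|=m_r$. Among any $r+1$ elements of $E$ there are two that are comparable. So if $a<b$ and the interval $[a,b]$ contains at least $kr+1$ elements of $E$, for some $k \geq 1$, then $z_a-z_b>k$.

Put $q_i=\#\{a \in E \mid a \geq i\}$ and $z'_i=q_i/r+\epsilon_i$, where $\epsilon_i=0$ for $i \in E$. For $i \notin E$ we choose $0<\epsilon_i<1/r$ in such a way that, for $i<j$ outside $E$, we have $\epsilon_i>\epsilon_j$ if $q_i=q_j$ and $\epsilon_i<\epsilon_j$ if $q_i>q_j$. Then $z'_1>\dots>z'_n$.

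Suppose that $z'_i-z'_j \geq k$ for an integer $k \geq 1$. Then $q_i-q_j \geq kr$. If equality holds, then $\epsilon_i \geq \epsilon_j$, which forces $j \in E$. In either case $[i,j]$ contains at least $kr+1$ elements of $E$, so $z_i-z_j>k$. Thus $\lfloor z'_i-z'_j \rfloor \leq \lfloor z_i-z_j \rfloor$ for all $i<j$.

Let $w' \in \fW$ label the alcove whose lower closure contains $z'$. These inequalities mean that $w=w's_1 \cdots s_l$ for some simple reflections $s_i$, with $\ell(w)=\ell(w')+l$. The stabilizer of $z'$ is $w'W_I(w')^{-1}$ for some $I$, and $w'$ is maximal in $w'W_I$. The corresponding numbers $b_i$ are the sizes of the classes of the $z'_j$ modulo $\Z$. The set $E$ lies in at most $r$ of these classes. Hence $\dim\ker x^r \geq m_r$ on $\overline{\scO_{w_I}}$.

The product $\puN_{w'}\uH_{s_1} \cdots \uH_{s_l}$ is a nonnegative combination of $p$-canonical basis elements, and $\puN_w$ occurs in it. Each of these elements is a nonnegative combination of Kazhdan--Lusztig basis elements. So $\uN_y$ occurs in the product, and $y \leq_{\mathrm{R}} y'$ for some $\uN_{y'}$ occurring in $\puN_{w'}$. By~\cite[Proposition~4.2]{jw}, the right descent set of $y'$ contains $I$. Hence $y \leq_{\mathrm{LR}} w_I$, and $\scO_y \subset \overline{\scO_{w_I}}$ by~\cite[Theorem~4(b)]{bezru-perverse}. This holds for every $r$, so the lemma follows from~\eqref{eqn:shi}.
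\end{proof}

\begin{proof}[End of the proof of Theorem~{\rm\ref{thm:main}}]
For $G=\mathrm{SL}_n$ and any $p$, combine~\eqref{eqn:union} with Lemma~\ref{lem:upper}.

For general $G$ and $p \geq h$, both sides of~\eqref{eqn:conj} are products over the quasi-simple factors of $G$. A factor whose Coxeter number is less than $p$ is covered by Section~\ref{sec:support}. A factor whose Coxeter number equals $p$ is $\mathrm{SL}_p$, since outside type $\mathbf{A}$ the Coxeter number is even and greater than $2$.
\end{proof}

\end{document}
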